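\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\def\O{\mathcal{O}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\F{\mathbb{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\begin{document}
\title{Very Free Curves of Low Degree on Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every characteristic, every smooth hypersurface of degree $d$ in $\P^n$ with $n\ge 36d+2$ contains very free rational curves of each degree $e\ge 4d$. They are dense in the space of all rational curves of degree $e$, which is irreducible. If $n>2d^2$, there is a very free curve of degree $d$, and in general there is none of smaller degree.
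\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p\ge 0$.

\begin{definition}[\cite{Kollar} II.3, IV.3]
A morphism $f:\P^1\to X$ to the smooth locus of a variety $X$ is a \emph{very free} curve if $f^*TX$ is ample. A variety carrying such a curve is \emph{separably rationally connected}. For $X\subset\P^n$, we write $\Mor_e(\P^1,X)$ for the scheme of morphisms of degree $e$.
\end{definition}

Zhu \cite{Zhu} showed that, whatever $p$ is, a \emph{general} hypersurface of degree $d\le n$ in $\P^n$ contains a very free curve of degree $d$. Chen--Zhu \cite{CZ} and Tian \cite{Tian} proved that general Fano complete intersections are separably rationally connected, and Coskun--Riedl \cite{CR} obtained sharp degree bounds for very free curves in the general case.

The results on \emph{all} smooth hypersurfaces mostly require $p$ to be large. Starr--Tian--Zong \cite{STZ} prove separable rational connectedness for $d<n$ and $p>d$, by finding free lines. Beheshti--Mukhopadhyay--Riedl \cite{BMR} find free lines for $d<n/2$ and $p\ge d$, among other cases. When $n$ is exponentially large in $d$, Browning--Vishe \cite{BV} and Browning--Sawin \cite{BS} show that $\Mor_e(\P^1,X)$ is irreducible of the expected dimension, and \cite{BS} bounds the locus of curves that are not very free. These two papers, like the recent work of Mishra \cite{Mishra} on spaces of morphisms, are confined to $p=0$ or $p>d$.

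Small characteristic does behave differently. Smooth Fano hypersurfaces need not contain free lines. Cheng \cite{Cheng} proved that for $n=d$ the least degree of a free curve is not even bounded by a linear function of $d$.

\begin{question}
For which $n$ and $d$ does every smooth hypersurface of degree $d$ in $\P^n$, in every characteristic, contain a very free curve of degree comparable to $d$?
\end{question}

We show that a lower bound on $n$ that is linear in $d$ is enough. We also allow singularities, with the convention $\dim\emptyset=-1$.

\begin{theorem}\label{main}
Let $X\subset\P^n_k$ be any hypersurface of degree $d\ge2$. Put $\nu=n-1-\dim\Sing X$, so that $\nu=n$ if $X$ is smooth. Assume one of the following:
\begin{enumerate}
\item $e\ge 4d$ and $\nu\ge 36d+2$;
\item $e\ge(1+\varepsilon)d$ and $\nu\ge 500d/\varepsilon^2$, for some $0<\varepsilon\le1$;
\item $e\ge d$ and $\nu\ge 2de+1$.
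\end{enumerate}
Then $\Mor_e(\P^1,X)$ is an irreducible normal local complete intersection of dimension $(n+1-d)e+n-1$, and its general member is very free.
\end{theorem}

\begin{cor}\label{cor}
In every characteristic, every smooth hypersurface of degree $d\ge 2$ in $\P^n_k$ contains a very free curve of degree $4d$ if $n\ge 36d+2$, and one of degree $d$ if $n>2d^2$.\qed
\end{cor}

Section \ref{example} shows that little more can be asked in two respects. If $d-1$ is a power of $p$, then in every dimension there is a smooth hypersurface with no very free curve of degree less than $d$. So the degree $d$ in Corollary \ref{cor} is optimal, and case (2) comes arbitrarily close to it within a linear range. Also, the bound $36d+2$ in case (1) cannot be lowered below $2d-2$. We do not expect the constant $36$ to be optimal, and we obtain no bound for Fano hypersurfaces of small index.

The proof counts points over finite fields, as in \cite{BV,BS}. Following Sawin's treatment of Waring's problem and Fermat hypersurfaces \cite{Sawin}, we estimate the error terms through the dimension of a singular locus and avoid Weyl differencing. The main new step is Proposition \ref{key}, which limits the number of terms with a large singular locus, for any equation and any $p$.

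\section{Very Free Curves and Linear Functionals}

\begin{notation}
Let $F$ be the equation of $X$, and let $F_0,\dots,F_n$ be its partial derivatives. We assume $\nu\ge1$. Let $S_m\subset k[s,t]$ be the space of forms of degree $m$. We evaluate forms at points of $\A^1$ by setting $s=1$.

For $e\ge2$, let $Q_e\subset S_e^{n+1}$ be the subscheme cut out by the $de+1$ coefficients of $F(f)$. Let $B_e\subset Q_e$ be the closed set of those $f$ for which the map
$$S_{e-2}^{n+1}\longrightarrow S_{de-2},\qquad \xi\longmapsto\sum_i\xi_iF_i(f)$$
is not surjective.
\end{notation}

\begin{lemma}\label{criterion}
Put $N=(n+1)(e+1)$. If $\dim B_e\le N-de-3$, then the conclusion of Theorem \ref{main} holds for $X$ and $e$.
\end{lemma}

\begin{proof}
Let $f\in Q_e\setminus B_e$. The forms $F_i(f)$ have no common zero, so $f$ defines a morphism of degree $e$ to the smooth locus of $X$. There are exact sequences
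\begin{equation}\label{euler}
0\to E\to\O(e)^{n+1}\to\O(de)\to0,\qquad 0\to\O\to E\to f^*TX\to0 .
\end{equation}
The condition $f\notin B_e$ says that $H^1(E(-2))=0$. Hence $E$ is ample, and so is $f^*TX$. Moreover $H^1(E)=0$, so the differential of $f\mapsto F(f)$ is surjective, and $Q_e$ is smooth of dimension $N-de-1$ at $f$.

Every component of $Q_e$ has dimension at least $N-de-1$, so none lies in $B_e$. Thus $Q_e$ is a complete intersection which is regular in codimension one, and it is normal by Serre's criterion. Being a cone, it is connected, hence irreducible. Finally, $\Mor_e(\P^1,X)$ is an open subscheme of $\P(Q_e)$ containing the complement of $\P(B_e)$.
\end{proof}

Every component of a closed cone passes through the origin. Hence any two closed cones $Z,Z'$ in a vector space satisfy
\begin{equation}\label{cones}
\codim(Z\cap Z')\le\codim Z+\codim Z'.
\end{equation}
For instance, the cone $C=\{F_0=\dots=F_n=0\}\subset\A^{n+1}$ meets $\{F=0\}$ in the cone over $\Sing X$. Therefore $\codim C\ge\nu$, even if $p$ divides $d$.

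\begin{definition}
For $e,l\ge0$, let $V_{e,l}$ be the dual space of $S_{(d-1)e+l}$. For $\lambda\in V_{e,l}$, consider the closed cone
$$Z(\lambda)=\{f\in S_e^{n+1} : \lambda(aF_i(f))=0\text{ for all }a\in S_l\text{ and all }i\}.$$
The \emph{rank} $\rk\lambda$ is the codimension of $Z(\lambda)$ in $S_e^{n+1}$. For real $r\ge0$, put
$$\Sigma_{e,l}(r)=\{\lambda\in V_{e,l}:\rk\lambda\le r\}.$$
\end{definition}

The set $\Sigma_{e,l}(r)$ is closed, by semicontinuity of the dimension of $\P(Z(\lambda))$. The set $B_e$ is the union of the sets $Z(\lambda)\cap Q_e$ over all nonzero $\lambda\in V_{e,e-2}$. For $\mu\in V_{e,e}$, the cone $Z(\mu)$ is the critical locus of the form $f\mapsto\mu(F(f))$, so $\rk\mu$ is the invariant used by Birch \cite{Birch}.

For a binary form $b$ and a functional $\lambda$, we write $b\lambda$ for the functional $P\mapsto\lambda(bP)$.

\begin{lemma}\label{rank}
Let $\lambda,\lambda'\in V_{e,l}$.
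\begin{enumerate}
\item $\rk(\lambda+\lambda')\le\rk\lambda+\rk\lambda'$, and $\rk(g\lambda)=\rk\lambda$ for $g\in\SL_2(k)$.
\item Let $0\le e'\le e$ and $0\le l'\le l$. For $w\in S_{e-e'}$ and $b\in S_{l-l'}$, the element $w^{d-1}b\lambda$ of $V_{e',l'}$ has rank at most $\rk\lambda$.
\item Some element of $V_{e,l}$ has rank at least $\nu\min(e+1,l+1)$.
\item If $l\ge d-2$ and $\lambda\ne0$, then $\rk\lambda\ge\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $Z(\lambda+\lambda')\supset Z(\lambda)\cap Z(\lambda')$, and (\ref{cones}) applies. Also $Z(g\lambda)=gZ(\lambda)$.

(2) We may assume $w\ne0$. By (\ref{cones}), the set of $f'\in S_{e'}^{n+1}$ with $wf'\in Z(\lambda)$ has codimension at most $\rk\lambda$. Since $F_i(wf')=w^{d-1}F_i(f')$, this set lies in $Z(w^{d-1}b\lambda)$.

(3) Put $\rho=\min(e+1,l+1)$, and take the sum of the evaluations at distinct points $c_1,\dots,c_\rho\in\A^1$. Elements of $S_l$ take arbitrary values at these points, so the associated cone is $\{f: f(c_1),\dots,f(c_\rho)\in C\}$. Elements of $S_e$ do so too, so this cone has codimension $\rho\codim C\ge\rho\nu$.

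(4) Since $l\ge d-2$, every monomial of degree $(d-1)e+l$ equals $w^{d-1}b$ for some monomials $w\in S_e$ and $b\in S_l$. So some $w^{d-1}b\lambda$ is a nonzero element of $V_{0,0}$. Its cone is $C$, and we conclude by (2).
\end{proof}

\section{Functionals of Small Rank}

In this section we bound the dimension of $\Sigma_{e,l}(r)$. The idea is that if it were large, a sum of a few transforms of it would fill a whole space $V_{e',l'}$, against Lemma \ref{rank} (3). As in Terracini's lemma, such sums are measured by tangent spaces.

\begin{definition}
A linear subspace of $V_{e,l}$ is \emph{$r$-tangent} if it is the image of the differential, at some point, of a morphism from a smooth variety to $V_{e,l}$ whose image lies in $\Sigma_{e,l}(r)$.
\end{definition}

\begin{lemma}\label{tangent}
\begin{enumerate}
\item There is an $r$-tangent subspace of $V_{e,l}$ of dimension $\dim\Sigma_{e,l}(r)$.
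\item The sum of an $r$-tangent and an $r'$-tangent subspace is $(r+r')$-tangent. If $T$ is $r$-tangent, then so are $gT$ and $w^{d-1}bT$, for $g,w,b$ as in Lemma \ref{rank}.
\item If $V_{e,l}$ itself is $r$-tangent, then $r\ge\nu\min(e+1,l+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the smooth locus of a reduced component of maximal dimension. For (2), add or transform the morphisms and use Lemma \ref{rank} (1) and (2). In (3), the differential is surjective at a point, so the morphism is dominant. Hence the closed set $\Sigma_{e,l}(r)$ is all of $V_{e,l}$, and Lemma \ref{rank} (3) applies.
\end{proof}

We first extend part (3) to subspaces of small codimension.

\begin{lemma}\label{smallcodim}
Let $T\subset V_{e,l}$ be $r$-tangent of codimension at most $u$, and let $j$ be an integer with $0\le j\le\min(l,d-2)$. Then
$$2r\ge\nu\min\Big(e+1-\frac{2u}{j+2},\ l-j+1\Big).$$
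\end{lemma}

\begin{proof}
We may assume $2u/(j+2)<e+1$. For $c\in\A^1$, put $R_c=k[t]/(t-c)^{j+1}$. Starting from $T_0=T$, we construct $r$-tangent subspaces $T_h\subset V_{e-h,l}$ whose annihilators $U_h\subset S_{(d-1)(e-h)+l}$ satisfy
$$\dim U_h\le u-h(j+2)/2 .$$
Suppose that, for some $c$, the image of $U_h$ in $R_c$ has dimension at least $(j+2)/2$. Then $h+1\le 2u/(j+2)$, so $h+1\le e$. Put $w=t-cs$ and $T_{h+1}=w^{d-1}T_h$. Its annihilator is $U_{h+1}=\{P:w^{d-1}P\in U_h\}$. As $d-1\ge j+1$, the space $w^{d-1}U_{h+1}$ lies in the kernel of $U_h\to R_c$, which gives the required bound on $\dim U_{h+1}$.

The construction stops at some $h\le 2u/(j+2)$. At this stage, the image of $U_h$ in every $R_c$ has dimension at most $(j+1)/2$. We claim that
\begin{equation}\label{fill}
b_1T_h+b_2T_h=V_{e-h,l-j}\quad\text{for some }b_1,b_2\in S_j .
\end{equation}
Otherwise the closed set
$$\{(b_1,b_2,[P]) : b_1P\in U_h,\ b_2P\in U_h\}\subset S_j^2\times\P(S_{(d-1)(e-h)+l-j})$$
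maps onto $S_j^2$. Let $I$ be an irreducible component dominating $S_j^2$. Choose $c\in\A^1$ such that $P(c)\ne0$ at some point of $I$. Then $b_2(c)P(c)\ne0$ on a dense open subset of $I$.

Hence, for general $(b_1,b_2)$, the element $b_1/b_2=(b_1P)/(b_2P)$ of $R_c$ is a quotient of two elements of the image of $U_h$, with unit denominator. Such a quotient is unchanged when both terms are scaled, so these quotients form a set of dimension at most $2\cdot\frac{j+1}{2}-1=j$. On the other hand $S_j\to R_c$ is bijective, so the elements $b_1/b_2$ are dense in $R_c$, which has dimension $j+1$. This contradiction proves (\ref{fill}).

By (\ref{fill}), the space $V_{e-h,l-j}$ is $2r$-tangent. Now apply Lemma \ref{tangent} (3).
\end{proof}

Subspaces of small codimension will come from adding translates. The proof of the next lemma is the usual argument for the uniqueness of a maximal destabilizing subobject.

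\begin{lemma}\label{translates}
Assume $p>0$. Let $M=ap^v$ with $1\le a<p$ and $v\ge0$, and let $V$ be the dual of $S_{M-1}$. Let $T\subset V$ be a subspace of dimension $\delta M$. For every $h\ge1$ there are $g_1,\dots,g_h\in\SL_2(k)$ such that $g_1T+\dots+g_hT$ has codimension at most $(1-\delta)^hM$.
\end{lemma}

\begin{proof}
A nonzero $\SL_2$-submodule of $S_{M-1}$ contains a nonzero vector fixed by all substitutions $t\mapsto t+cs$, so it contains $s^{M-1}$. It therefore contains all the forms $(s+ct)^{M-1}$. These span $S_{M-1}$, because no binomial coefficient $\binom{M-1}{i}$ with $0\le i<M$ is divisible by $p$, by Lucas's theorem. Thus $S_{M-1}$ and $V$ are irreducible.

For a subspace $W\subset V$, let $\varphi(W)$ be the minimum of $\dim(W\cap gT)$ over $g\in\SL_2(k)$. The function $\varphi$ is $\SL_2$-invariant. The minimum is attained for general $g$, so
$$\varphi(W_1+W_2)+\varphi(W_1\cap W_2)\ge\varphi(W_1)+\varphi(W_2).$$
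Let $\theta$ be the maximum of $\varphi(W)/\dim W$ over $W\ne0$. By this inequality, the subspaces with $\varphi(W)=\theta\dim W$ are closed under sums. The largest of them is nonzero and invariant, so it is $V$. Hence $\theta=\delta$.

It follows that, for any $W$ and general $g$,
$$\codim(W+gT)\le M-\dim W-\delta M+\delta\dim W=(1-\delta)\codim W .$$
The lemma follows by induction on $h$.
\end{proof}

\begin{prop}\label{key}
Assume $p>0$, and let $l\in\{e-2,e\}$. For all $r>0$ we have
$$\dim\Sigma_{e,l}(r)\le Kr/\nu,$$
where one may take
\begin{enumerate}
\item $K=12d$, if $e\ge4d$;
\item $K=160d/\varepsilon^2$, if $(1+\varepsilon)d\le e\le4d$ and $0<\varepsilon\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
We first pass to a space to which Lemma \ref{translates} applies. Let $M_0=\dim V_{e,l}=de\pm1$, and let $M=ap^v$ be the leading term of the base $p$ expansion of $M_0$. Then $M_0/2<M\le M_0$. Put $x=M/d$, so that
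$$(e-1)/2\le x\le e+1 .$$
Let $e'$ be the least integer such that $e'\ge x-1$ and such that $l':=M-1-(d-1)e'$ is at most $l$. The integer $e$ has both properties, so $0\le e'\le e$. By minimality, either $e'<x$ or $l'+d-1>l$. Hence
\begin{equation}\label{window}
e'+1\ge x,\qquad l'+1\ge\min(x,\ e-d+1).
\end{equation}
In particular $l'\ge0$, and $\dim V_{e',l'}=M$.

Since $M_0-M=(d-1)(e-e')+(l-l')$, Lemma \ref{rank} (2) shows that the linear map $\lambda\mapsto(s^{M_0-M}\lambda,\ t^{M_0-M}\lambda)$ sends $\Sigma_{e,l}(r)$ into $\Sigma_{e',l'}(r)^2$. It is injective because $2M\ge M_0$. Writing $\dim\Sigma_{e',l'}(r)=\delta M$, we obtain
$$\dim\Sigma_{e,l}(r)\le2\delta M .$$

Now suppose that an integer $j$ and a real number $m$ satisfy
\begin{equation}\label{jm}
0\le j\le d-2,\qquad 0<m\le\min(x/2,\ l'-j+1).
\end{equation}
Let $h\ge0$ be the largest integer with $2hr<\nu m$. We claim that
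\begin{equation}\label{growth}
(1-\delta)^h>\frac{j+2}{4d}.
\end{equation}
For $h=0$ the left side is $1$, and this is clear. If it fails for $h\ge1$, Lemmas \ref{tangent} and \ref{translates} give an $hr$-tangent subspace of $V_{e',l'}$ of codimension at most $u=x(j+2)/4$. By (\ref{window}) we have $e'+1-2u/(j+2)\ge x/2$. Lemma \ref{smallcodim} then gives $2hr\ge\nu m$, a contradiction. This proves (\ref{growth}). Since $2(h+1)r\ge\nu m$, we also have
\begin{equation}\label{bound}
\dim\Sigma_{e,l}(r)\le 4\,(h+1)\delta\cdot\frac{M}{m}\cdot\frac r\nu .
\end{equation}

In case (1), take $j=d-2$ and $m=x/2$. Since $e\ge4d$, both $x-d+2$ and $e-2d+3$ are at least $x/2$, so (\ref{jm}) follows from (\ref{window}). Here (\ref{growth}) reads $(1-\delta)^h>1/4$, and this implies $(h+1)\delta\le3/2$. Indeed, otherwise $h\ge1$ and $1-\delta<(2h-1)/(2h+2)$, whereas
$$\Big(\frac{2h+2}{2h-1}\Big)^h\ge4 .$$
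The last inequality is checked directly for $h\le3$. For $h\ge4$, the estimate $\log(1+z)\ge2z/(2+z)$ shows that the logarithm of the left side is at least $6h/(4h+1)>\log4$. As $M/m=2d$, (\ref{bound}) gives $K=12d$.

In case (2), put $y=e-d+1$, so that $\varepsilon d<y\le3d+1$. Take $j=\lfloor y/8\rfloor$ and $m=y/4$. We have $x\ge y/2$, hence $l'+1\ge y/2$, and (\ref{jm}) holds. By (\ref{growth}) we have $(1-\delta)^h>\varepsilon/32$, so
$$(h+1)\delta\le1+\log(32/\varepsilon)\le5/\varepsilon .$$
Moreover $M\le de+1\le d(y+d)\le2dy/\varepsilon$, so $M/m\le8d/\varepsilon$. Now (\ref{bound}) gives $K=160d/\varepsilon^2$.
\end{proof}

\section{An Example}\label{example}

The limits of Theorem \ref{main} are visible on Fermat hypersurfaces. Both observations below are well known. The first rests on the description of the tangent bundle used by Shen \cite{Shen} and Cheng \cite{Cheng}.

\begin{prop}
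Let $X\subset\P^n$, $n\ge3$, be the smooth hypersurface $x_0^d+\dots+x_n^d=0$, where $d$ is invertible in $k$.
\begin{enumerate}
\item If $d=q+1$ with $q>1$ a power of $p$, then every very free curve on $X$ has degree at least $d$.
\item If $n\le2d-3$, then $\dim\Mor_e(\P^1,X)>(n+1-d)e+n-1$ for all large $e$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $f:\P^1\to X$ have degree $e$ with $1\le e\le q$. The kernel of $(f_i):\O^{n+1}\to\O(e)$ is $\bigoplus\O(-a_i)$, with $a_i\ge0$ and $\sum a_i=e$. Since $F_i(f)=f_i^q$, pulling back by Frobenius shows that the bundle in (\ref{euler}) is $E=\bigoplus\O(e-qa_i)$. Hence
$$\dim\Hom(E,\O)=\sum_{a_i\ge1}(qa_i-e+1)\ge2 .$$
So some nonzero map $E\to\O$ vanishes on the subsheaf $\O\subset E$. It factors through $f^*TX$, which therefore is not ample.

(2) Pair off the coordinates and impose $x_{2i+1}=\zeta x_{2i}$ with $\zeta^d=-1$, setting any unpaired coordinate equal to zero. This gives a linear subspace of $X$ of dimension $\lfloor(n-1)/2\rfloor$. The maps of degree $e$ to it form a family of dimension $\lfloor(n+1)/2\rfloor(e+1)-1$, and $\lfloor(n+1)/2\rfloor>n+1-d$.
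\end{proof}

\section{Proof of the Main Theorem}

We use the estimate of Hooley and Katz in the following form.

\begin{lemma}[\cite{Hooley}, \cite{GL} Theorem 6.1]\label{hooley}
Let $G$ be a form of degree $d\ge2$ in $m$ variables over $\F_q$. Let $\gamma$ be the codimension in $\A^m$ of the common zero locus of its partial derivatives. Then
$$\#\{z\in\F_q^m:G(z)=0\}=q^{m-1}+O(q^{m-\gamma/2}),$$
where the implied constant depends only on $m$ and $d$.
\end{lemma}

\begin{proof}
If $\gamma\le2$ this is elementary: either $G=0$ and $\gamma=0$, or $G$ has at most $dq^{m-1}$ zeros. If $\gamma\ge3$, then $G$ defines a normal hypersurface $Y\subset\P^{m-1}$ whose singular locus has dimension at most $\sigma=m-\gamma-1$. The cited theorem states that
$$\#Y(\F_q)=\#\P^{m-2}(\F_q)+O(q^{(\dim Y+\sigma+1)/2}),$$
with a constant bounded in terms of $m$ and $d$. Multiplying by $q-1$ gives the claim.
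\end{proof}

\begin{prop}\label{count}
Assume that $F$ is defined over a finite field with algebraic closure $k$, and let $e\ge d$. Let $0<K\le\nu/3$ be such that $\dim\Sigma_{e,l}(r)\le Kr/\nu$ for $l\in\{e-2,e\}$ and all $r>0$. Then, with $N=(n+1)(e+1)$,
$$\dim B_e\le N-de-1-(\nu-3K).$$
\end{prop}

\begin{proof}
Let $\F_q$ run over the finite extensions of the field of definition. In this proof, $\#$ counts $\F_q$-points, all functionals are defined over $\F_q$, and implied constants are independent of $q$ and of the functionals.

For $\lambda\in V_{e,e-2}$ and $\mu\in V_{e,e}$, put
$$\Delta(\lambda,\mu)=\#\{f\in Z(\lambda):\mu(F(f))=0\}-q^{-1}\#Z(\lambda).$$
For a given $f$, the number of $\mu$ with $\mu(F(f))=0$ is $q^{de+1}$ if $F(f)=0$, and $q^{de}$ otherwise. Hence
\begin{equation}\label{orth}
\sum_\mu\Delta(\lambda,\mu)=(q^{de+1}-q^{de})\,\#(Z(\lambda)\cap Q_e).
\end{equation}

We bound $\Delta(\lambda,\mu)$ in two ways. First, $Z(\lambda)$ is cut out by equations of degree $d-1$, so B\'ezout's inequality gives
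$$|\Delta(\lambda,\mu)|\le\#Z(\lambda)=O(q^{N-\rk\lambda}).$$
Second, put $N'=\dim S_{e-2}^{n+1}$ and consider the form of degree $d$
$$G(f,\xi)=\mu(F(f))+\lambda\Big(\sum_i\xi_iF_i(f)\Big)$$
on $S_e^{n+1}\times S_{e-2}^{n+1}$. For fixed $f$ it is an affine linear function of $\xi$, which is constant exactly when $f\in Z(\lambda)$. Therefore
$$\#\{G=0\}=q^{N+N'-1}+q^{N'}\Delta(\lambda,\mu).$$
If all partial derivatives of $G$ vanish at $(f,0)$, then $f\in Z(\mu)$. Applying (\ref{cones}) with the subspace $\xi=0$, we see that their common zero locus has codimension at least $\rk\mu$. Lemma \ref{hooley} now gives $\Delta(\lambda,\mu)=O(q^{N-\rk\mu/2})$. Altogether,
$$\Delta(\lambda,\mu)=O(q^{N-r(\lambda,\mu)}),\qquad r(\lambda,\mu)=\max(\rk\lambda,\ \tfrac12\rk\mu).$$

Every $\F_q$-point of $B_e$ lies in $Z(\lambda)$ for some nonzero $\lambda$ defined over $\F_q$. By (\ref{orth}),
$$\#B_e=O\Big(q^{N-de-1}\sum_{\lambda\ne0}\sum_\mu q^{-r(\lambda,\mu)}\Big).$$
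The values of $r(\lambda,\mu)$ in this sum are half-integers between $\nu$ and $N$, by Lemma \ref{rank} (4). The pairs with a given value $r$ lie in $\Sigma_{e,e-2}(r)\times\Sigma_{e,e}(2r)$, so there are $O(q^{3Kr/\nu})$ of them. Since $3K\le\nu\le r$, they contribute $O(q^{3K-\nu})$ to the double sum. Hence
$$\#B_e=O(q^{N-de-1-(\nu-3K)}).$$
The bound on $\dim B_e$ follows from the Lang--Weil estimate \cite{LW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{criterion}, we need to show that $\dim B_e\le N-de-3$.

In case (3), the set $B_e$ is covered by the cones $Z(\lambda)$ with $[\lambda]\in\P(V_{e,e-2})=\P^{de-2}$. Lemma \ref{rank} (4) gives
$$\dim B_e\le(N-\nu)+(de-2)\le N-de-3 .$$

For the other two cases, choose a finitely generated subring $A\subset k$ containing the coefficients of $F$. The equations of $\Sing X$ and of $B_e$ are defined over $A$, and their formation commutes with specialization. After inverting a nonzero element of $A$, the form $F$ is nonzero in every fiber, and the fibers of both loci have constant dimension. Passing to a closed point of $\operatorname{Spec}A$, we may therefore assume that $F$ is defined over a finite field with algebraic closure $k$.

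In case (1), Proposition \ref{key} applies with $K=12d$. In case (2), we may assume $e\le4d$, since otherwise we are in case (1); then it applies with $K=160d/\varepsilon^2$. In both cases $\nu-3K\ge2$, and Proposition \ref{count} gives $\dim B_e\le N-de-3$.
\end{proof}

\end{document}
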